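# Random hyperbolic surfaces with long boundaries & the stable carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Weil–Petersson random hyperbolic surfaces of genus $0$ with $n$ holes, whose boundary lengths are weighted by a critical measure with a heavy tail of index $\alpha\in(1,2)$. We show that, after dividing distances by $n^{1/(2\alpha)+o(1)}$, they converge to the $\alpha$-stable carpet or gasket of Curien, Miermont and Riera. We then show that such weights arise when a random punctured sphere is cut along a random multicurve. This is a hyperbolic version of the $O(\mathfrak n)$ loop model, and we identify the scaling limit of its gasket in the dense and dilute phases. The proofs rest on the encoding of a surface by its cut locus seen from a cusp, which we reduce to a Galton–Watson tree with centered labels.

## 1 Introduction

The Brownian sphere is the scaling limit of many models of random planar geometry. The purpose of this work is to show that Weil–Petersson random surfaces also reach the stable universality classes.

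**Weil–Petersson random surfaces.** Let $\mathcal M_{0,n}(L_1,\dots,L_n)$ be the moduli space of hyperbolic spheres with $n$ labeled geodesic boundaries of the given lengths, a length $0$ standing for a cusp. We call both kinds of ends **holes**. This space carries the Weil–Petersson measure $\mathrm{WP}$, of finite mass $V_{0,n}(L_1,\dots,L_n)$ [Mir07]. See [Pet26] for a survey of the resulting random surfaces, and [HT22] for the regime of many cusps.

Budd and Curien [BC25] proved that a random sphere with $n$ cusps, rescaled by $n^{-1/4}$, converges to the Brownian sphere. One may also let the boundary lengths fluctuate [BZ24]. Castro [Cas23] found that suitably tuned weights then produce macroscopic holes and new exponents in the partition functions. As far as we know, the metric geometry of this *non-generic* phase has remained open.

**Random planar maps with large faces.** The analogous question for maps was raised by Le Gall and Miermont [LGM11], who obtained subsequential limits of dimension $2\alpha$. It was settled by Curien, Miermont and Riera [CMR25]. Their limit $(\mathbf m_\alpha,D^*,\mathrm{Vol})$, recalled in Section 7.1, is a Sierpiński carpet for $\alpha\ge3/2$ and is called the stable gasket for $\alpha<3/2$. Such maps appear as gaskets of $O(\mathfrak n)$ loop models [BBG12, Bud18].

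**Main results.** Given a measure $\mu$ on $[0,\infty)$, let $\mathcal S_n$ be the random surface with law proportional to
$$\mu(\mathrm dL_1)\cdots\mu(\mathrm dL_n)\,\mathrm{WP}(\mathrm dX),\qquad X\in\mathcal M_{0,n+2}(0,0,L_1,\dots,L_n).$$
Its first two cusps are the **origin** and the **root**. We write $J_k,I_k$ for the Bessel functions and $c_0$ for the first zero of $J_0$. We say that $\mu$ satisfies $(\mathrm H_\alpha)$ if:

* $\mu(\{0\})>0$, and $\mu((0,\varepsilon])=O(\varepsilon)$ as $\varepsilon\to0$;
* there is $\beta\in(0,c_0/2\pi)$ such that
$$x:=\frac\beta\pi J_1(2\pi\beta)=2\int I_0(\beta L)\,\mu(\mathrm dL),\qquad \beta J_0(2\pi\beta)=\int L\,I_1(\beta L)\,\mu(\mathrm dL);\tag{1}$$
* the probability measure $\nu(\mathrm dL)=\frac2xI_0(\beta L)\mu(\mathrm dL)$ has a regularly varying tail of index $-\alpha$.

We then choose $\ell_n=n^{1/\alpha+o(1)}$ such that $n\,\nu((\ell_n,\infty))\to1/|\Gamma(1-\alpha)|$. Let $\mathcal S_n^\circ$ be the surface $\mathcal S_n$ without the cusp neighborhoods bounded by horocycles of length $1$.

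**Theorem 1** (Stable scaling limits). *Let $\alpha\in(1,2)$ and assume $(\mathrm H_\alpha)$. Then*
$$\big(\mathcal S_n^\circ,\sqrt{\beta/\ell_n}\cdot\mathrm d_{\rm hyp}\big)\xrightarrow[n\to\infty]{(d)}(\mathbf m_\alpha,D^*),$$
$$\Big(\mathcal S_n,\sqrt{\beta/\ell_n}\cdot\mathrm d_{\rm hyp},\frac{\mathrm{Area}}{2\pi n}\Big)\xrightarrow[n\to\infty]{(d)}(\mathbf m_\alpha,D^*,\mathrm{Vol}),$$
*for the Gromov–Hausdorff and Gromov–Prokhorov topologies respectively.*

Our second result shows that $(\mathrm H_\alpha)$ arises naturally. Consider pairs $(X,\Gamma)$, where $X$ is a hyperbolic sphere with $N+2$ cusps and no boundary, $N\geq 1$, and $\Gamma$ is an integral multicurve that does not separate the first two cusps. Thus $\Gamma$ is a set of $|\Gamma|\ge0$ disjoint simple closed geodesics with positive integer multiplicities. Give such a pair the weight
$$\frac{x_0^N}{N!}\;\mathfrak n^{|\Gamma|}\,e^{-2\beta\,\mathrm{length}_X(\Gamma)}\;\mathrm{WP}(\mathrm dX).\tag{2}$$
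Let $x_*(\mathfrak n,\beta)$ be the supremum of the values $x_0$ for which the total weight is finite. The **gasket** is the component of $X\setminus\Gamma$ containing the first two cusps, seen as a surface with geodesic boundary.

**Theorem 2** (Gasket of a random multicurve). *For every $\mathfrak n\in(0,2)$ there is $\beta_*\in(0,c_0/2\pi)$ with the following property. If $\beta\le\beta_*$ and $x_0=x_*(\mathfrak n,\beta)$, the total weight (2) is finite. Conditioned to have $n+2$ holes, the gasket has the law of $\mathcal S_n$ for a measure $\mu$ satisfying $(\mathrm H_\alpha)$, where*
$$\alpha=\frac32-\frac1\pi\arccos\frac{\mathfrak n}2\quad\text{if }\beta<\beta_*,\qquad\alpha=\frac32+\frac1\pi\arccos\frac{\mathfrak n}2\quad\text{if }\beta=\beta_*.$$
*Moreover $\ell_n$ is of order $n^{1/\alpha}$. In particular the gasket converges to $\mathbf m_\alpha$ as in Theorem 1.*

For $\mathfrak n=1$, the weight (2) is the Laplace transform of the multicurve counting studied by Mirzakhani [Mir08]. For all small $\beta$, the limit is then the $7/6$-stable gasket, of dimension $7/3$.

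**When the spine meets a funnel.** We follow the strategy of [BC25]. The cut locus from a cusp, or *spine*, is a tree on which $\mathrm{WP}$ becomes Lebesgue measure. Its labels record distances to the cusp, and the rerooting trick of Le Gall [LG13] turns a limit for the labels into a limit for the metric.

The extension of this encoding to boundaries is due to Budd, Meeusen and Zonneveld [BMZ25]. We include a proof, because we need explicit coordinates for the funnels. From [CMR25] we use the construction of $\mathbf m_\alpha$ and its rerooting invariance. The separation of large and small faces goes back to [LGM11], and the gasket decomposition to [LGM11, BBG12]. We also recall that Budd has discussed stable limits and loop models for hyperbolic surfaces in lectures. Our contribution is the proof of Theorems 1 and 2.

The paper has three parts. Part I gives the encoding and proves Theorem 2. Part II establishes the scaling limit of the labels. Part III returns to the surfaces and proves Theorem 1.

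### Index of notation

| Symbol | Meaning |
|---|---|
| $\varphi$; $v_j,w_j$ | coordinates at inner vertices; at boundary vertices |
| $\Lambda(e)$, $\rho_e=e^{-\Lambda(e)}$ | label and radius of an edge |
| $\mathrm{Dev}$, $\widehat X$ | development; surface completed by funnels |
| $K$, $M$, $\xi$ | child edges of a white vertex; free leaves of a cluster; white children |
| $(Y,Z)$ | stable excursion and its label process |

We write $f\asymp g$ when $f/g$ is bounded above and below by positive constants. The constants $c,C$ may change from line to line.

# Part I. Tree encoding of spheres with boundaries

## 2 Background on hyperbolic surfaces

We normalize $\mathrm{WP}$ so that $V_{0,4}(0,0,0,0)=2\pi^2$. Put $S(y)=\frac{\sqrt y}\pi J_1(2\pi\sqrt y)$. Since $S'(y)=J_0(2\pi\sqrt y)$, the function $S$ is increasing and strictly concave on $[0,(c_0/2\pi)^2]$. We use three known facts.

**Trees with angles** [BC25]. Take a plane binary tree. An *allowed configuration* gives an angle $\varphi(e,o)>0$ to each inner vertex $o$ and incident edge $e$, and sets $\varphi(e,o)=0$ if $o$ is a leaf. The three angles at an inner vertex sum to $\pi$, and
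$$\varphi(e,o)+\varphi(e,o')<\pi\quad\text{for every edge }e=\{o,o'\}.\tag{3}$$
Let $a_m$ be the total Lebesgue measure of these configurations over all trees rooted at a leaf and having $m$ other leaves, with $a_1=1$. Then $\mathsf Z(x)=\sum_ma_mx^m$ is the inverse function of $S$, with radius of convergence $S((c_0/2\pi)^2)$. Under the law proportional to $x^m\,\mathrm{Leb}$, if the tree is explored from the root, the pair of angles revealed at each inner vertex has a bounded conditional density.

**Volumes** [Bud22, BZ24]. Let $R$ be the formal series in $\mu$ solving $S(R)=2\int I_0(L\sqrt R)\,\mu(\mathrm dL)$. Then
$$\sum_{n\ge1}\frac1{n!}\int V_{0,n+2}(L,L',L_1,\dots,L_n)\prod_i\mu(\mathrm dL_i)=\frac12\int_0^RI_0(L\sqrt y)\,I_0(L'\sqrt y)\,\mathrm dy.\tag{4}$$

**Penner's formula** [Pen12]. Up to sign, the Weil–Petersson form is
$$2\sum_{\text{triangles}}\mathrm d\log(\lambda_2/\lambda_1)\wedge\mathrm d\log(\lambda_3/\lambda_1),\tag{5}$$
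where $\lambda_1,\lambda_2,\lambda_3$ are the lambda-lengths of the sides of a triangle in an ideal triangulation.

This remains true at fixed boundary lengths if arcs spiral into the boundaries. Indeed, the lambda-lengths of the lifts of such an arc differ by constant factors. The shears are therefore the usual linear functions of the $\log\lambda$, plus constants. In shear coordinates, the Poisson bracket has constant coefficients that do not depend on the boundary lengths [Foc97].

## 3 The spine and its tree

### 3.1 Decorated trees

Fix $L_1,\dots,L_n\ge0$ and put $L_0=0$.

**Definition 3** (Decorated tree). Consider a plane tree with **white** vertices $0,\dots,n$, rooted at $0$, and unlabeled **inner** vertices of degree $3$. A white vertex with $L=0$ must be a leaf. A decoration consists of:

* angles at the inner vertices, summing to $\pi$ at each of them and satisfying (3), with $\varphi=0$ at white vertices;
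* two positive vectors $(v_j)$ and $(w_j)$, indexed by $\mathbb Z/(k+1)$ and each of sum $L/2$, at every white vertex with $L>0$ and degree $k+1$.

The edges at a white vertex are $e_0,\dots,e_k$ in contour order, with $e_0$ leading to the root. Put $g(v)=\log(e^v-1)$. We label the root edge by $0$ and define the other labels by
$$\Lambda(e)-\Lambda(e')=\log\frac{\sin\varphi(e,o)}{\sin\varphi(e',o)},\qquad\Lambda(e_j)-\Lambda(e_{j-1})=w_j-v_j+g(v_j)-g(v_{j-1}),\tag{6}$$
at inner and white vertices respectively. Set $\rho_e=e^{-\Lambda(e)}$.

### 3.2 Developing the surface

Follow the contour of the tree. When it runs along $e$ from $o$ to $o'$, take a semicircle of radius $\rho_e$ orthogonal to $\mathbb R$. Remove an angle $\varphi(e,o)$ from its right end and an angle $\varphi(e,o')$ from its left end. The remaining arc, called a **side**, is non-empty by (3). Place the sides from right to left:

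* at an inner vertex, consecutive sides meet, since their ends have the same height by (6);
* at a white vertex with $L=0$, they meet on $\mathbb R$;
* at a white vertex with $L>0$, leave between $e_{j-1}$ and $e_j$ a **gap** of length $\rho_{e_j}(1-e^{-v_j})(e^{w_j}-1)$.

Let $\mathfrak w$ be the total width. Let $\mathrm{Dev}$ be the region above this chain in the upper half-plane, with horizontal period $\mathfrak w$. Glue the two sides of each edge by the orientation-preserving isometry that preserves heights along them, and call the result $\widehat X$.

A corner between edges $e,e'$ at an inner vertex $o$ has angle $\varphi(e,o)+\varphi(e',o)$, so the total angle at $o$ is $2\pi$. The point $\infty$ gives the origin cusp. A white vertex with $L=0$ gives a cusp, whose horocycle of length $1$ has Euclidean diameter $\rho_e$.

**The funnels.** Consider a white vertex with $L>0$, and extend $v,w$ periodically. Put $\bar v_0=\bar w_0=0$, $\bar v_{j+1}=\bar v_j+v_j$ and $\bar w_j=\bar w_{j-1}+w_j$. For a constant $c>0$, set
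$$A_j=e^{\bar v_j+\bar w_j},\qquad p_j=\sum_{i<j}A_i(e^{v_i}-1),\qquad q_j=A_j-p_j,\qquad d_j=c\,e^{2\bar v_j}.$$
Then
$$q_j+p_{j+1}=A_je^{v_j},\qquad q_{j-1}+p_j=A_je^{-w_j}.\tag{7}$$
In particular $q_j-q_{j-1}=A_j(1-e^{-w_j})$, and $q_j>0$.

Let $H_j$ be the horoball of diameter $d_j$ at $p_j$. This family is invariant under $z\mapsto e^Lz$. The map $\psi_j(z)=d_j/(p_j-z)$ sends $H_j$ to $\{\operatorname{Im}z>1\}$. The bisector of $H_j$ and $H_{j+1}$ ends at $-q_j$, and $\psi_j$ maps it to a semicircle of radius
$$\frac{\sqrt{d_jd_{j+1}}}{p_{j+1}-p_j}=c\,\exp\big(\bar v_{j+1}-\bar w_j-g(v_j)\big).$$
By (6), we can choose $c$ so that this radius is $\rho_{e_j}$ for all $j$. Then $d_j/A_j=\rho_{e_j}(1-e^{-v_j})$, and $\psi_j$ maps $[-q_j,-q_{j-1}]$ onto $[d_j/A_j,\,e^{w_j}d_j/A_j]$. This is exactly our gap.

Hence this end of $\widehat X$ is a funnel with core length $L$. Near the gap, the funnel is the half-disk $\psi_j(\{\operatorname{Re}z<0\})$, with diameter $[0,d_j/p_j]$. By (7), this diameter extends beyond the gap, on the left and on the right, by at least
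$$\rho_{e_j}(1-e^{-v_j})\qquad\text{and}\qquad\rho_{e_{j-1}}(1-e^{-v_{j-1}})(1-e^{-w_{j-1}}).\tag{8}$$

Thus $\widehat X$ is complete. Its convex core $X$ belongs to $\mathcal M_{0,n+2}(0,0,L_1,\dots,L_n)$.

**Theorem 4** (Tree encoding; [BC25, BMZ25]). *The map from decorated trees to surfaces $X$ is injective, its image has full measure, and it pulls $\mathrm{WP}$ back to $2^{n-1}$ times Lebesgue measure. A point of $\mathrm{Dev}$ at height $H\le\mathfrak w$ is at distance $\log(\mathfrak w/H)$ from the origin horocycle of length $1$.*

*Proof.* The logarithm of the height descends to a $1$-Lipschitz function on $\widehat X$, and varies at unit speed along vertical lines. This gives the distance formula, and shows that the glued sides form the cut locus from the origin. The surface therefore determines the tree and the angles. It also determines the $p_j,q_j$ up to scale, hence $v,w$ by (7). This proves injectivity.

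Each edge $e$ has a dual geodesic arc $\gamma_e$ from the origin to itself. Its lambda-length is $1/\rho_e$, and its midpoint is the top of the semicircle of $e$. These arcs cut $X$ into an ideal triangle for each inner vertex, a self-folded triangle for each white leaf with $L=0$, and a crown for each boundary. We cut each crown into the triangles $(p_j,p_{j+1},\infty)$.

We now evaluate the summands of (5). An inner triangle has lambda-lengths proportional to the sines of its angles, and contributes $\pm\mathrm d\varphi_1\wedge\mathrm d\varphi_2$. A self-folded triangle at a cusp contributes $0$. The triangle $(p_j,p_{j+1},\infty)$ has lambda-lengths $d_j^{-1/2}$, $1/\rho_{e_j}$ and $d_{j+1}^{-1/2}$, and contributes
$$\pm\big(\mathrm d\bar w_j-\tfrac12\mathrm d\log c\big)\wedge\mathrm dv_j.$$
Since $\sum_j\mathrm dv_j=0$, a crown contributes $\pm\sum_{j=1}^k\mathrm d\bar w_j\wedge\mathrm dv_j$. There are $n-1$ Darboux pairs in all, which gives the factor $2^{n-1}$.

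It remains to compare total masses. Weight each non-root white vertex by $2\mu(\mathrm dL)$, and let $R'$ be the exponential generating function of decorated trees. The two simplices at a vertex with $k$ child edges have joint volume $(L/2)^{2k}/k!^2$. Decomposing at the white vertices closest to the root gives
$$R'=\mathsf Z\Big(2\int I_0(L\sqrt{R'})\,\mu(\mathrm dL)\Big).\tag{9}$$
So $R'=R$. By (4) with $L=L'=0$, the image has mass $V_{0,n+2}(0,0,L_1,\dots,L_n)$. ∎

## 4 Multicurves and enumeration

This section proves Theorem 2. We construct a candidate measure $\mu$, and then check that it describes the gasket. Summing over multiplicities, a geodesic of length $L$ in the support of $\Gamma$ has weight $\mathfrak n\,\omega(\beta L)$, where $\omega(t)=1/(e^{2t}-1)$.

### 4.1 A positive operator

For $f\ge0$ on $[0,1)$ put
$$(\mathcal Af)(\eta)=\int_0^\infty\mathrm dt\;t\,\omega(t)\,I_0(t\sqrt\eta)\int_0^1f(\eta')\,I_0(t\sqrt{\eta'})\,\mathrm d\eta',$$
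$$(\mathcal Tf)(\eta)=\int_\eta^1(\eta'-\eta)\,(\mathcal Af)''(\eta')\,\mathrm d\eta'.$$
Both operators are positive. Let $h_\sigma(\eta)=(1-\eta)^\sigma$.

**Lemma 5** (Barriers). *We have $\mathcal Ah_{-1/2}\le h_{-1/2}$. For $\sigma\in(1,2)$, the derivative $(\mathcal Ah_\sigma)'(1)$ is finite, and*
$$\frac{h_\sigma}{\sin\pi(\sigma-1)}-\mathcal Th_\sigma\asymp h_2.$$

*Proof.* Sonine's integral gives $\int_0^1h_\sigma(\eta)I_0(t\sqrt\eta)\,\mathrm d\eta=2^{\sigma+1}\Gamma(\sigma+1)\,t^{-\sigma-1}I_{\sigma+1}(t)$. For $\sigma=-1/2$ this equals $2\sinh(t)/t$. Hence $\mathcal Ah_{-1/2}=\int_0^\infty e^{-t}I_0(t\sqrt\eta)\,\mathrm dt=h_{-1/2}$.

Let $\sigma\in(1,2)$. From $I_{\sigma+1}\le I_{1/2}$ and the asymptotics of Bessel functions,
$$\Big(1-\frac Ct\Big)\frac{e^{-t}}{\sqrt{2\pi t}}\le\omega(t)\,I_{\sigma+1}(t)\le\frac{e^{-t}}{\sqrt{2\pi t}}.$$
The upper bound shows that $(\mathcal Ah_\sigma)'(1)<\infty$.

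Now expand $\partial_\eta^2I_0(t\sqrt\eta)=\sum_k\frac{(t/2)^{2k+4}}{k!(k+2)!}\eta^k$. By the duplication formula, the coefficient of $\eta^k$ in $(\mathcal Ah_\sigma)''$ is at most
$$\frac{\Gamma(\sigma+1)}{\pi\,k!}\cdot\frac{\Gamma(k+\frac94-\frac\sigma2)\,\Gamma(k+\frac{11}4-\frac\sigma2)}{\Gamma(k+3)},$$
and at least $1-O(1/k)$ times this value. The coefficient of $\eta^k$ in $h_\sigma''/\sin\pi(\sigma-1)$ is $\frac{\Gamma(\sigma+1)}{\pi\,k!}\Gamma(k+2-\sigma)$.

By strict log-convexity of $\Gamma$, the first expression is smaller than the second, and their ratio is $1-O(1/k)$. So the difference $h_\sigma''/\sin\pi(\sigma-1)-(\mathcal Ah_\sigma)''$ has positive coefficients of size $O(k^{-\sigma})$. It is therefore bounded above and below on $[0,1)$. Integrating twice from $1$ gives the claim. ∎

Put $\theta=\mathfrak n/2<1$. Since $\mathcal Th_{3/2}\le h_{3/2}$, the operator $\mathcal G=\sum_{k\geq0}(\theta\mathcal T)^k$ is bounded for the norm $\sup|f|/h_{3/2}$.

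Let $\sigma_-<3/2<\sigma_+$ be the solutions in $(1,2)$ of $\sin\pi(\sigma-1)=\theta$. These are the two exponents of Theorem 2. By Lemma 5, $E_\pm:=h_{\sigma_\pm}-\theta\mathcal Th_{\sigma_\pm}\asymp h_2$. Iterating gives
$$\mathcal GE_+=h_{\sigma_+},\qquad\Psi:=\lim_{k\to\infty}(\theta\mathcal T)^kh_{\sigma_-}=h_{\sigma_-}-\mathcal GE_-.\tag{10}$$
Thus $\Psi\ge0$, $\Psi=\theta\mathcal T\Psi$, and $\Psi\sim h_{\sigma_-}$ as $\eta\to1$.

### 4.2 Construction of the weights

For $\beta\le c_0/2\pi$ put
$$\Sigma_\beta(\eta)=S(\beta^2)-\beta^2S'(\beta^2)(1-\eta)-S(\beta^2\eta).$$
We have $\Sigma_\beta\asymp h_2$ and $\Sigma_\beta\le C\beta^4h_2$. The function
$$\beta\longmapsto\beta^2J_0(2\pi\beta)-\theta\,(\mathcal A\mathcal G\Sigma_\beta)'(1)$$
is continuous, positive for small $\beta>0$, and negative at $c_0/2\pi$. Let $\beta_*$ be its first positive zero.

For $\beta\le\beta_*$, there is a unique $b\ge0$ such that $\Phi=\mathcal G\Sigma_\beta+b\Psi$ satisfies
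$$\theta(\mathcal A\Phi)'(1)=\beta^2J_0(2\pi\beta).$$
We have $b=0$ exactly when $\beta=\beta_*$. Define $x_0$ by $2x_0=S(\beta^2)-\theta\mathcal A\Phi(1)$. Since $\Phi=\Sigma_\beta+\theta\mathcal T\Phi$, we obtain
$$\Phi(\eta)=2x_0-S(\beta^2\eta)+\theta\,\mathcal A\Phi(\eta),\qquad\Phi(1)=\Phi'(1)=0.\tag{11}$$
If $x_0\le0$, then $\Phi\le\theta\mathcal A\Phi$. Iterating from $\Phi\le Ch_{-1/2}$ would give $\Phi=0$, which is false. So $x_0>0$. Put
$$W(L)=\frac{\beta^2}4\int_0^1\Phi(\eta)\,I_0(\beta L\sqrt\eta)\,\mathrm d\eta,\qquad\mu(\mathrm dL)=x_0\delta_0+\mathfrak n\,\omega(\beta L)\,L\,W(L)\,\mathrm dL.$$

**Proposition 6** (Dense and dilute weights). *The measure $\mu$ satisfies $(\mathrm H_\alpha)$, with $\alpha=\sigma_-$ if $\beta<\beta_*$ and $\alpha=\sigma_+$ if $\beta=\beta_*$. Moreover $\ell_n\asymp n^{1/\alpha}$.*

*Proof.* The density of $\mu$ is bounded near $0$. Equation (11) reads
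$$\Phi(\eta)=2\int I_0(\beta L\sqrt\eta)\,\mu(\mathrm dL)-S(\beta^2\eta),\tag{12}$$
so (1) holds. As $L\to\infty$, the density of $\nu$ is equivalent to a constant times $\int_0^1\Phi(1-\varepsilon)e^{-\beta L\varepsilon/2}\,\mathrm d\varepsilon$. By Karamata's theorem, it suffices to show that $\Phi(1-\varepsilon)\asymp\varepsilon^\alpha$ and that this function is regularly varying at $0$.

If $b>0$, then $\Phi\sim b\,h_{\sigma_-}$ and we are done. Suppose that $b=0$, and write $\sigma=\sigma_+$. Since $\Sigma_\beta\asymp E_+$, (10) gives $\Phi\asymp h_\sigma$.

Let $\lambda\to0$. The convex functions $\varepsilon\mapsto\lambda^{-\sigma}\Phi(1-\lambda\varepsilon)$ have subsequential limits $\phi\asymp\varepsilon^\sigma$. We pass to the limit in $\Phi=\Sigma_\beta+\theta\mathcal T\Phi$. To do so, substitute $t=2l/\lambda$ and use $I_0(t\sqrt{1-\lambda\varepsilon})\sim e^{t-\varepsilon l}/\sqrt{2\pi t}$, with domination provided by $h_\sigma$. We get
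$$\phi(\varepsilon)=\frac\theta\pi\int_0^\infty\phi(\varepsilon')\,\frac{\varepsilon^2}{\varepsilon'^2(\varepsilon+\varepsilon')}\,\mathrm d\varepsilon'.$$
The function $\varepsilon^\sigma$ solves this equation. So $\phi/\varepsilon^\sigma$ is a bounded harmonic function for a random walk on the multiplicative group $(0,\infty)$ whose step has a positive density. It is constant by the Choquet–Deny theorem. Hence $\Phi(1-\lambda\varepsilon)/\Phi(1-\lambda)\to\varepsilon^\sigma$. ∎

### 4.3 Proof of Theorem 2

For a measure $\mu'$, let
$$W[\mu'](L)=\sum_{n\ge2}\frac1{n!}\int V_{0,n+1}(L,L_1,\dots,L_n)\prod_i\mu'(\mathrm dL_i).$$
Its derivative in the direction $\delta_{L'}$ is the series (4).

For the measure $t\mu$, the series $R$ sums to the smallest solution $R(t)$ of (9). Since $\Phi>0$ on $[0,1)$, the value $R(t)$ increases from $0$ to $\beta^2$ as $t$ goes from $0$ to $1$. It equals $y$ when $t=S(y)/(2\int I_0(L\sqrt y)\mu(\mathrm dL))$. Integrating (4) over $t$ and using (12), we find $W[\mu]=W$.

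Let $W'(L)$ be the total weight, defined as in (2), of disks with boundary length $L$ carrying cusps and a non-peripheral multicurve. Cut along the outermost geodesics and apply Mirzakhani's integration formula [Mir07]. The gasket is then weighted by
$$\mu'=x_0\delta_0+\mathfrak n\,\omega(\beta L)\,L\,W'(L)\,\mathrm dL,$$
and $W'=W[\mu']$. Induction on the depth of nesting gives $W'\le W$, so $\mu'\le\mu$.

Put $f(\eta)=\int I_0(\beta L\sqrt\eta)\,(\mu-\mu')(\mathrm dL)$, a bounded function. The series (4) is increasing in the measure, so
$$W(L)-W'(L)\le\frac{\beta^2}2\int_0^1I_0(\beta L\sqrt\eta)\,f(\eta)\,\mathrm d\eta.$$
Therefore $f\le\theta\mathcal Af$, and $f=0$ by Lemma 5. Thus $\mu'=\mu$, and the total weight (2) is $\beta^2/2$.

Finally, a larger cusp weight gives a measure at least $\mu+\varepsilon\delta_0$ for some $\varepsilon>0$. For such a measure, (9) has no solution in $[0,\beta^2]$, because $\Phi\ge0$. It has none beyond $\beta^2$, because $\nu$ has no exponential moment. The total weight is then infinite, so $x_0=x_*(\mathfrak n,\beta)$. Proposition 6 completes the proof. ∎

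# Part II. Limits of random labeled trees

From now on, $\mu$ is any measure satisfying $(\mathrm H_\alpha)$.

## 5 A monotype Galton–Watson tree

Cutting a decorated tree at its white vertices leaves binary trees with angles, which we call **clusters**. A cluster may be a single edge. No inequality links two different clusters, so the white vertices play the role of the cut-edges of [BC25]. We define two laws.

* A *random cluster* has a root leaf and $M\ge1$ free leaves. Its law is $\beta^{-2}x^M\,\mathrm{Leb}$, which is a probability since $\mathsf Z(x)=\beta^2$.
* A *random white vertex* has a length $L$ with law $\nu$, and $K$ child edges with
$$\mathbb P(K=k\mid L)=\frac{(\beta L/2)^{2k}}{k!^2\,I_0(\beta L)}.$$
Its vectors $v,w$ are independent and uniform. Its child edges carry independent random clusters, whose $\xi=M_1+\dots+M_K$ free leaves carry independent white vertices.

In the product of these densities over a tree, all powers of $x$ and $\beta$ cancel, except for one factor $\beta^{-2}$. By Theorem 4, the tree of $\mathcal S_n$ is therefore a random cluster attached to the root, together with its descendants, conditioned to have $n$ non-root white vertices.

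Since $x$ is below the radius of convergence of $\mathsf Z$, the variable $M$ has an exponential tail. Its mean is $\bar m=x/(\beta^2J_0(2\pi\beta))$. We have $\mathbb EK=\frac\beta x\int LI_1(\beta L)\mu(\mathrm dL)$, so (1) gives $\mathbb E\xi=1$. From $\mathbb E[s^K\mid L]=I_0(\beta L\sqrt s)/I_0(\beta L)$ and Chernoff's bound,
$$\mathbb P\big(|K-\beta L/2|>t\mid L\big)\le C\exp\big(-c\min(t,\,t^2/(1+L))\big).\tag{13}$$
Hence, with $B=B_n=\frac12\bar m\beta\,\ell_n$, we have $n\,\mathbb P(\xi>tB)\to t^{-\alpha}/|\Gamma(1-\alpha)|$.

The white vertices thus form a critical aperiodic Galton–Watson forest in the $\alpha$-stable domain of attraction. By Kemperman's formula and the local limit theorem,
$$\mathbb P(\text{$r$ trees have $N$ vertices in total})\le\frac{Cr}{NB_N},\tag{14}$$
and for fixed $r$ this probability is equivalent to $c\,r/(NB_N)$. In particular the conditioning event has probability at least $n^{-2}$ for large $n$.

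We now number the non-root white vertices $0,\dots,n-1$ in depth-first order.

**Lemma 7** (Regularity). *For $C$ large enough, the following hold with probability tending to $1$.*

1. *Every cluster has $M\le C\log n$, and all its angles at inner vertices exceed $n^{-C}$.*
2. *All $v_j,w_j$ lie in $[n^{-C},C\log n]$.*
3. *There is no chain of $C\log n$ white vertices, each being the last white child of the previous one.*
4. *Every white vertex satisfies*
$$|K-\beta L/2|\le L^{2/3}+\log^4n,\qquad\max_{j\le K}|M_1+\dots+M_j-j\bar m|\le K^{2/3}+\log^4n.$$
5. *Uniformly in $i$, the number of cusps among the first $i$ white vertices is $\nu(\{0\})\,i+O(n^{2/3})$.*

*Proof.* It suffices to bound each failure probability by $O(n^{-3})$ for $n$ independent white vertices. We may restrict to $K\le n$.

Item 1 follows from the tail of $M$ and the bounded density of the angles. For item 2, given $L$ and $K\ge1$, we have $\mathbb P(v_j>t)=(1-2t/L)_+^K$. With (13), this gives $\mathbb P(v_j>t)\le Ce^{-ct}$. It also gives $\mathbb P(v_j<t\mid L,K)\le2Kt/L$, and we use $\mathbb P(0<L<\varepsilon)=O(\varepsilon)$ for the short boundaries.

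A given vertex starts a chain of length $h$ as in item 3 with probability at most $\mathbb P(\xi\ge1)^{h-1}$. Items 4 and 5 are Chernoff bounds. ∎

We call this the **regular event**.

## 6 Scaling limits

Let $Y$ be the normalized excursion of the spectrally positive stable process with Laplace exponent $\lambda^\alpha$. Denote its jumps by $(t_i,\Delta_i)$, and put $\underline Y_{s,t}=\inf_{[s,t]}Y$. Given independent standard Brownian bridges $\mathsf b_i$, set
$$Z_t=\sum_{t_i\le t}\sqrt{\Delta_i}\;\mathsf b_i\Big(\frac{(\underline Y_{t_i,t}-Y_{t_i-})^+}{\Delta_i}\Big).\tag{15}$$
The series converges in $L^2$ given $Y$, and $Z$ has a continuous version [LGM11].

Let $Q_i=\sum_{a<i}(\xi_a-1)$ be the Łukasiewicz path. Let $\Lambda_i$ be the label of the parent edge of the white vertex $i$.

**Theorem 8** (Convergence of coding functions). *For the Skorokhod and uniform topologies respectively,*
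$$\Big(\frac{Q_{\lfloor nt\rfloor}}B,\ \sqrt{\beta/\ell_n}\,\Lambda_{\lfloor nt\rfloor}\Big)_{0\le t\le1}\xrightarrow[n\to\infty]{(d)}(Y,Z).$$

The proof takes the rest of this section.

### 6.1 Step 1: Reduction to bridges

By (14) and the equivalent that follows it, the size of the root cluster is tight, and one tree of the forest contains all but $O_{\mathbb P}(1)$ of the white vertices. On the regular event, the remaining vertices change the labels by $O_{\mathbb P}(\log^2n)$. We may thus work with a single Galton–Watson tree conditioned to have $n$ vertices. By [Duq03], the path $Q/B$ converges to $Y$, and the height of the tree is $O_{\mathbb P}(n/B)$.

Let $\mathcal F$ be generated by the white tree and all the variables $L,K,M$. Given $\mathcal F$, the vectors $v,w$ and the clusters are independent. If $a$ is a strict ancestor of $i$, written $a\prec i$, let $j(a,i)$ be the index of the edge of $a$ leading to $i$. By (6),
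$$\Lambda_i-\Lambda_0=\sum_{a\prec i}\big(\mathsf B_a(j(a,i))+r_{a,i}\big),\qquad\mathsf B_a(j)=\sum_{h=1}^j(w_h-v_h).$$
Here $r_{a,i}$ is $g(v_j)-g(v_0)$ plus the increment of $\Lambda$ across the $j$-th cluster of $a$.

**All these terms are centered given $\mathcal F$.** For $\mathsf B_a$ and $g(v_j)-g(v_0)$, this follows from exchangeability. The law of a cluster given $M$ is invariant under moving the root to the next leaf. The increments of $\Lambda$ between consecutive leaves are therefore identically distributed and sum to zero, so they are centered.

Replace each of the two parts of $r_{a,i}$ by $0$ when item 1 or 2 of Lemma 7 fails for the corresponding cluster or vertex. These conditions are invariant under the symmetries just used. The modified terms are thus centered, and they are $O(\log^2n)$.

Fix $0<\delta<\frac12(\frac2\alpha-1)$. On the regular event, $|\mathsf B_a|\le L_a/2\le Cn^\delta$ whenever $\xi_a\le n^\delta$. Apply Azuma's inequality along each of the $n$ ancestral lines. The terms $r_{a,i}$, together with the $\mathsf B_a$ for which $\xi_a\le n^\delta$, contribute at most
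$$O_{\mathbb P}\big(n^\delta\sqrt{n/B}\,\log n\big)=o_{\mathbb P}(\sqrt B),$$
uniformly in $i$.

### 6.2 Step 2: Boundaries of intermediate length

Say that $a$ has *class* $k$ if $\xi_a>n^\delta$ and $2^{-k-1}B<\xi_a\le2^{-k}B$. Fix $\alpha-1<\gamma'<\gamma<1$.

**Lemma 9** (Few ancestors in each class). *With probability tending to $1$ as $n\to\infty$ and then $k_0\to\infty$, the following holds for all $k\ge k_0$. There are at most $2^{3k}$ vertices of class $k$, and each of them has at most $2^{\gamma k}$ strict ancestors of class $k$.*

*Proof.* Put $r(u)=\xi_u+\sum_{a\prec u}(\xi_a-1)$. This is the number of subtrees hanging from the ancestral line of $u$. It is at most a constant times the maxima of $Q$ and of its version for the mirror tree. Up to an event of arbitrarily small probability, we may therefore assume that $r(u)\le AB$ for all $u$, with $A$ a large constant, and that the height is below $n/2-1$.

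Let $\hat\xi_1,\hat\xi_2,\dots$ be independent size-biased copies of $\xi$. The spine decomposition and (14) show that, for $F\geq0$,
$$\mathbb E\Big[\sum_{\substack{u\text{ at height }h\\ r(u)\le AB}}F\big((\xi_a)_{a\prec u},\xi_u\big)\Big]\le CAB\;\mathbb E\Big[F(\hat\xi_1,\dots,\hat\xi_h,\xi);\ \max_{i\le h}\hat\xi_i\le AB+1\Big]$$
for $h<n/2-1$. On the right-hand side, the variables are unconditioned.

The first index with $\hat\xi_i>AB+1$ is geometric, with parameter $\asymp B/n$. By Potter's bounds, $\hat\xi$ falls in class $k$ with probability at most $C2^{\gamma'k}B/n$, and $\xi$ does so with probability at most $C2^{2k}/n$. Now sum over $h$. The expected number of vertices of class $k$ with at least $H$ strict ancestors of class $k$ is at most
$$C_A\,2^{2k}\exp\big(-c_AH2^{-\gamma'k}\big).$$
Take $H=0$ and $H=2^{\gamma k}$, and apply Markov's inequality. ∎

Given $\mathcal F$, we can write
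$$\mathsf B_a(j)=\tfrac L2\big(U'_{(j)}-U_{(j)}\big),\tag{16}$$
where $U_{(j)}$ and $U'_{(j)}$ are the order statistics of two independent uniform samples of size $K$. For a vertex of class $k$, item 4 of Lemma 7 gives $L\asymp K\asymp2^{-k}B$. The Dvoretzky–Kiefer–Wolfowitz inequality then shows that $\max_j|\mathsf B_a(j)|$ is sub-Gaussian, with variance parameter $C2^{-k}B$.

For any $i$, the class-$k$ contribution to $\Lambda_i$ has two parts. One is a value of $\mathsf B_a$, where $a$ is the last class-$k$ ancestor of $i$. The other is the sum over the strict class-$k$ ancestors of $a$. This sum depends only on $a$, and has at most $2^{\gamma k}$ independent centered terms.

By a union bound over $a$, the class-$k$ contribution is at most $Ck\,2^{(\gamma-1)k/2}\sqrt B$ for all $i$, except with probability $C2^{3k}e^{-k^2}$. Both bounds are summable in $k$. So the classes $k\ge k_0$ contribute uniformly at most $\varepsilon\sqrt B$, with probability close to $1$, once $k_0$ is large.

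### 6.3 Step 3: Long boundaries

Assume, by Skorokhod's representation, that $Q/B\to Y$ almost surely. The vertices with $\xi_a>2^{-k_0}B$ correspond to the finitely many jumps with $\Delta_i>2^{-k_0}$. For such a vertex, $a/n\to t_i$, and $L_a/\ell_n\to\Delta_i$ by item 4 of Lemma 7.

If $u$ descends from the $\chi$-th white child of $a$, then $\xi_a-\chi=\min_{a<l\le u}Q_l-Q_a$. By item 4 again, uniformly in $u$,
$$\frac{j(a,u)}{K_a}=1-\frac{\min_{a<l\le u}Q_l-Q_a}{\xi_a}+o(1).$$
By (16) and Donsker's theorem, $\mathsf B_a(\lfloor K_a\,\cdot\rfloor)$ is asymptotically a standard Brownian bridge multiplied by $\frac{L_a}2\sqrt{2/K_a}\sim\sqrt{L_a/\beta}$. These bridges are independent given $\mathcal F$. They vanish at both ends, and their law is invariant under time reversal.

Hence the contribution of these vertices, multiplied by $\sqrt{\beta/\ell_n}$, converges uniformly to the sum (15) restricted to $\Delta_i>2^{-k_0}$. By Steps 1 and 2, we may let $k_0\to\infty$. This proves Theorem 8. ∎

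# Part III. Convergence of the surfaces

## 7 Convergence to the stable carpets

### 7.1 Construction of the limit

For $s\le t$ put
$$\mathfrak z(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big).$$
Say that $s<t$ are **identified** if $Y_t=Y_{s-}$ and $Y>Y_{s-}$ on $(s,t)$. These are the pairs glued in the looptree coded by $Y$.

Let $D^*$ be the largest pseudo-metric on $[0,1]$ that is bounded by $\mathfrak z$ and vanishes on identified pairs. Then $\mathbf m_\alpha=[0,1]/\{D^*=0\}$, and $\mathrm{Vol}$ is the image of Lebesgue measure.

By the main theorem of [CMR25], this space is the scaling limit of Boltzmann maps with large faces. It therefore inherits their rerooting invariance: for independent uniform $U,V$,
$$D^*(U,V)\overset{(d)}=Z_U-\min Z.\tag{17}$$

### 7.2 Bounds on distances

We work on the regular event. Distances are measured in $\widehat X$, in which $\mathcal S_n$ is convex. Let $y_e\in\widehat X$ be the highest point of the sides of $e$, and write $y_i$ when $e$ is the parent edge of the white vertex $i$. There are at most $4n$ sides. Lemma 7 and (6) give the following facts.

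* **(a)** The radii of consecutive sides are within a factor $n^C$. A side of $e$, with its adjacent gaps, has width at most $n^C\rho_e$. The height of $y_e$ lies in $[n^{-C}\rho_e,\rho_e]$.
* **(b)** Between the first visits of two consecutive white vertices, the contour runs along $O(\log^2n)$ sides. The same holds before the first of these visits and after the last one.

For (b), the contour climbs back through $O(\log n)$ clusters by item 3, and each cluster has $O(\log n)$ sides by item 1.

**Proposition 10** (Schaeffer-type bounds). *Let $\mathfrak c$ be the origin horocycle of length $1$. For $i\le j$,*
$$\mathrm d(y_i,y_j)\le\Lambda_i+\Lambda_j-2\max\Big(\min_{[i,j]}\Lambda,\ \min_{[0,i]\cup[j,n-1]}\Lambda\Big)+O(\log^3n),\tag{18}$$
$$\mathrm d(y_i,\mathfrak c)=\Lambda_i-\min_l\Lambda_l+O(\log^3n).\tag{19}$$
*If $j$ is the first vertex after the descendants of $i$, then $\mathrm d(y_i,y_j)=O(\log^3n)$.*

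*Proof.* Take two sides, and let $\rho$ be the largest radius in one of the two contour intervals joining them. By (a), this interval has width at most $n^{C}\rho$. Go up vertically from one highest point to the height $n^{C}\rho$, move horizontally, and go down to the other. This path stays in $\mathrm{Dev}$, and its horizontal part has length at most $1$. Hence, for the corresponding edges,
$$\mathrm d(y_e,y_{e'})\le\log(\rho/\rho_e)+\log(\rho/\rho_{e'})+O(\log n).$$
By (a) and (b), every side in the interval has a label within $O(\log^3n)$ of some $\Lambda_l$ with $l$ in the corresponding range. This gives (18).

We have $\log\mathfrak w=\max_e\log\rho_e+O(\log n)$, so (19) follows from Theorem 4.

For the last claim, the second side of the parent edge of $i$ lies $O(\log^2n)$ sides before the first visit of $j$. The highest points of consecutive sides are at distance $O(\log n)$. ∎

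**Proposition 11** (Density of the marked points). *The Hausdorff distance between $\mathcal S_n^\circ$ and $\{y_0,\dots,y_{n-1}\}$ is $O(\log^3n)$. If $i$ is a cusp, its horocycle of length $1$ is within $O(\log n)$ of $y_i$.*

*Proof.* The second claim follows from (a), since this horocycle has Euclidean diameter $\rho_e$. For the first one, it suffices by (b) to work with all the points $y_e$.

By (a), the point $y_e$ is within $O(\log n)$ of the midpoint of $\gamma_e$, which lies in $\mathcal S_n$. A simple arc does not enter the length-$1$ neighborhood of a cusp at which it does not end. Moreover $y_e$ is outside the neighborhood of the origin. So $y_e$ is within $O(\log n)$ of $\mathcal S_n^\circ$.

Conversely, let $z\in\mathcal S_n^\circ$ have height $H$ in $\mathrm{Dev}$. It lies above a side of some edge $e$, or above an adjacent gap. We claim that $H\ge n^{-C'}\rho_e$ for a large constant $C'$.

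Suppose not. Since the angles exceed $n^{-C}$, the point $z$ then lies above a gap, or within horizontal distance $H^2/\rho_e$ of an end of the side at a white vertex. At a cusp, this puts $z$ inside the horoball of diameter $\rho_e$. At a boundary, the margins (8) are at least $n^{-C}\rho_e$, so $z$ lies in the funnel. Both are impossible.

We also have $H\le\mathfrak w\le n^{C'}\max_e\rho_e$. Follow the contour from $e$ until the first side, of an edge $e'$, with $\rho_{e'}\ge n^{-C'}H$. By (a) and the claim, all the sides met have radius at most $n^{C'}H$. Going up, across and down as before joins $z$ to $y_{e'}$ with length $O(\log n)$. ∎

**Proposition 12** (Equidistribution of area). *There is a partition of $\mathcal S_n$ into $n$ sets of area $2\pi$ such that the $i$-th set, apart from an area $O(1/n)$, is within $O(\log^3n)$ of $y_i$.*

*Proof.* Use the triangulation from the proof of Theorem 4. Give each non-root white vertex the triangle of its own piece that is adjacent to its parent edge. A cluster with $M$ free leaves has $M-1$ inner triangles, and one more triangle adjacent to its root edge, on the parent's side. Distribute these $M$ triangles among the $M$ free leaves. Every vertex $i$ then receives two triangles. Each has a side $\gamma_e$ with $e$ in the cluster of the parent edge of $i$.

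The inscribed circle of such a triangle touches $\gamma_e$ at distance $|\log(\lambda'/\lambda'')|$ from its midpoint, where $\lambda',\lambda''$ are the two other lambda-lengths. This distance is $0$ for a cusp, some $v_j$ for a crown, and a difference of labels for an inner triangle. It is always $O(\log n)$. Finally, the part of an ideal triangle at distance more than $\log n$ from its center has area $O(1/n)$. ∎

### 7.3 Identifications and rerooting

Put $D_n(s,t)=\sqrt{\beta/\ell_n}\;\mathrm d(y_{\lfloor ns\rfloor},y_{\lfloor nt\rfloor})$, with $y_n=y_0$. By (18) and Theorem 8, these pseudo-metrics are asymptotically equicontinuous. Along a subsequence, we may assume that the convergence of Theorem 8 holds almost surely, and that $D_n$ converges uniformly to a continuous pseudo-metric $D\le\mathfrak z$.

**Proposition 13** (Identifications in $Y$). *Almost surely, $D(s,t)=0$ for every identified pair. Hence $D\le D^*$.*

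*Proof.* Suppose first that $s$ is a jump time. Then $t$ is the first return of $Y$ to $Y_{s-}$. By the Markov property, $Y$ goes strictly below this level immediately after $t$. Let $a_n$ be the vertex corresponding to the jump, and $b_n$ the first vertex after its descendants. Then $a_n/n\to s$ and $b_n/n\to t$. The last claim of Proposition 10 gives $D(s,t)=0$.

Now let $s$ be a continuity time with $(s,t)\neq(0,1)$, the pair $(0,1)$ being covered by $D\le\mathfrak z$. Fix $s<s+\varepsilon<r<t$. Almost surely, $Y$ takes values below its left limit just before each jump. It follows that $\underline Y_{s+\varepsilon,r}>Y_s$. The function $u\mapsto\underline Y_{u,r}$ increases only by jumps [LGM11, CK14]. So there is a jump time $s'\in(s,s+\varepsilon]$ with $Y_s\le Y_{s'-}<\underline Y_{s',r}$.

The time $t'$ identified with $s'$ lies in $[r,t]$, and $D(s',t')=0$ by the first case. Let $\varepsilon\to0$ and $r\to t$, and use the continuity of $D$. ∎

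### 7.4 Proof of Theorem 1

Pick two distinct cusps $I,J$ uniformly among the white vertices $0,\dots,n-1$ with $L=0$. By item 5 of Lemma 7, the pair $(I/n,J/n)$ converges to independent uniform variables $(U,V)$, which are independent of $(Y,Z,D)$.

The law of $\mathcal S_n$ is invariant under exchanging the origin with the cusp $I$. So the distance between the horocycles of $I$ and $J$ has the same law as the distance between those of the origin and $J$. By (19), Proposition 11 and (17),
$$D(U,V)\overset{(d)}=Z_V-\min Z\overset{(d)}=D^*(U,V).$$
Since $D\le D^*$, we get $D(U,V)=D^*(U,V)$ almost surely. By continuity, $D=D^*$. The limit does not depend on the subsequence, so $D_n\to D^*$ in distribution for the uniform topology.

The correspondence between $y_{\lfloor ns\rfloor}$ and the class of $s$ in $\mathbf m_\alpha$ thus has vanishing distortion. It couples the uniform measure on the $y_i$ with $\mathrm{Vol}$. Since $\log^3n=o(\sqrt{\ell_n})$, Proposition 11 gives the Gromov–Hausdorff convergence, and Proposition 12 gives the Gromov–Prokhorov convergence. ∎

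### 7.5 A few questions

* Our boundary lengths are sampled jointly with the surface. What is the limit if one first samples independent heavy-tailed lengths, and then a surface with these lengths?
* Theorem 2 concerns the intrinsic metric of the gasket, conditioned on its number of holes. Does the whole surface, decorated by $\Gamma$, converge?
* For $\beta>\beta_*$, we expect the gasket to converge to the Brownian sphere. We do not prove this.
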